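\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,cite}
\usepackage{hyperref}

\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Collapse for the Zakharov system]{Finite time collapse for the \\ three-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

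\begin{abstract}
We construct smooth, finite energy solutions of the $3d$ Zakharov system that blow up in finite time. They follow the supersonic self-similar law predicted for Langmuir collapse in the 1970s, and they concentrate prescribed masses at finitely many prescribed points. In particular, there are radial blowup solutions with any positive mass and any energy.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

We study the formation of singularities for the Zakharov system on $\R^3$:
\begin{equation}\label{Z0}
i\partial_t u+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2.
\end{equation}
The complex field $u$ models the envelope of a Langmuir wave in a plasma, and the real field $n$ models the fluctuation of the ion density. With the ion velocity $v$ as a third unknown, the system reads
\begin{equation}\label{Z}
i\partial_t u+\Delta u=nu,\qquad \partial_tn+\nabla\cdot v=0,\qquad \partial_tv+\nabla(n+|u|^2)=0.
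\end{equation}
It is locally well-posed in the energy space $H^1\times L^2\times L^2$, and it conserves the \emph{mass} and the \emph{energy}
\[
M(u)=\int|u|^2\,dx,\qquad E(u,n,v)=\int|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2\,dx.
\]

The shape of the singularity is given by a \emph{collapse profile}, that is, a smooth radial solution $(P,N)$ of
\begin{equation}\label{PN}
-\Delta P+P+NP=0,\qquad (\Lambda+2)(\Lambda+\tfrac72)N=\Delta(P^2),\qquad \Lambda:=y\cdot\nabla.
\end{equation}
We fix the profile provided by Proposition~\ref{P:profile}, for which $P$ is a positive, decreasing Schwartz function and $|N(y)|\lesssim\langle y\rangle^{-2}$. We write $H^\infty=\bigcap_kH^k(\R^3)$.

\begin{theorem}\label{T}
Let $x_1,\dots,x_K\in\R^3$ be distinct, let $M_1,\dots,M_K>0$, and let $E_0\in\R$. There exist $T\in(0,\infty)$ and a solution $(u,n,v)\in C^\infty([0,T);H^\infty)$ of \eqref{Z} with energy $E_0$ that blows up at time $T$ in the following way. Set
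\[
b_p=\frac{M_p^{1/2}}{\|P\|_{L^2}},\qquad \lambda_p(t)=\bigl[\tfrac32b_p(T-t)\bigr]^{\frac23}.
\]
There are real phases $\theta_p(t)$ such that for every integer $k\geq0$,
\begin{equation}\label{Tu}
\biggl\|u(t)-\sum_{p=1}^Ke^{i\theta_p}\frac{b_p}{\lambda_p^{3/2}}P\Bigl(\frac{\cdot-x_p}{\lambda_p}\Bigr)\biggr\|_{\dot H^k}\lesssim_k(T-t)^{\frac13-\frac23k},
\end{equation}
and $\mathcal R(t):=n(t)-\sum_p\lambda_p^{-2}N\bigl(\frac{\cdot-x_p}{\lambda_p}\bigr)$ obeys
\begin{equation}\label{Tn}
\|\mathcal R(t)\|_{L^2}\lesssim(T-t)^{-\frac14},\qquad \|\mathcal R(t)\|_{L^\infty}\lesssim(T-t)^{-\frac34}.
\end{equation}
If $K=1$ and $x_1=0$, the solution can be taken radial.
\end{theorem}

\smallskip

\emph{Context and motivation.}

\smallskip

Zakharov \cite{Zakharov} derived his equations in 1972 and predicted that Langmuir waves collapse in finite time. For the scalar model \eqref{Z0} in three dimensions, formal and numerical studies \cite{BZS,ZS,LPSSW} indicate that the collapse has width $(T-t)^{2/3}$ and is governed by \eqref{PN}. See \cite{SS,CCS2} for surveys. This regime is only asymptotically self-similar, since \eqref{Z0} has no scaling symmetry.

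Finite time blowup has been proved in the two neighboring dimensions. Glangetas and Merle \cite{GM1,GM2} found exact self-similar solutions in two dimensions. Krieger and Schmid \cite{KS} constructed solutions that concentrate the ground state in the energy-critical dimension four.

In the physical dimension three, Merle \cite{MerleV} used a virial identity to show that radial solutions of negative energy blow up in finite \emph{or infinite} time. Guo, Nakanishi, and Wang \cite{GNW} proved that radial solutions below the ground state either scatter or are unbounded in this same sense. Masselin \cite{Masselin1} proved that \eqref{PN} has infinitely many radial solutions. Lower bounds on the rate of a possible finite time blowup appear in \cite{Masselin2,CCS1}. To our knowledge, it has remained open whether any finite energy solution of \eqref{Z} blows up in finite time.

Theorem~\ref{T} answers this question and shows that the predicted law does occur. It also shows that no condition on the values of the mass and energy can prevent collapse. This differs from the two-dimensional case, in which blowup requires at least the mass of the ground state \cite{GM2}.

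\begin{corollary}\label{C}
For any $M_0>0$ and $E_0\in\R$, there is a radial $H^\infty$ solution of \eqref{Z} with mass $M_0$ and energy $E_0$ whose maximal forward lifespan is a bounded interval $[0,T)$. As $t\to T$ we have $|u(t)|^2\rightharpoonup M_0\delta_0$ and
\[
(T-t)\|u(t)\|_{L^\infty}\to\tfrac23P(0),\quad \|\nabla u(t)\|_{L^2}\sim(T-t)^{-\frac23},\quad \|n(t)\|_{L^2}\sim(T-t)^{-\frac13}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T} with $K=1$, $x_1=0$, and $M_1=M_0$. The case $k=0$ of \eqref{Tu} gives the value of the mass and the limit of $|u|^2$. The case $k=1$ and \eqref{Tn} give the rates for $\nabla u$ and $n$, so the solution cannot be continued in the energy space. Since $\|f\|_{L^\infty}^2\lesssim\|f\|_{\dot H^1}\|f\|_{\dot H^2}$, the remainder in \eqref{Tu} is $\cO((T-t)^{-2/3})$ in $L^\infty$. Finally, $b_1\lambda_1^{-3/2}=\frac23(T-t)^{-1}$.
\end{proof}

In particular, the finite time alternative in \cite{MerleV} and \cite{GNW} is realized.

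\smallskip

\emph{Outline of the proof.}

\smallskip

Our starting point is the argument by which Baker, Li, and Murphy \cite{BLM} construct asymptotic traveling waves for the cubic NLS with an external potential. They solve the equation from a time near the asymptotic regime and control the error with a Lyapunov functional. The potential destroys the conservation of this functional, and the defect is quadratic in the error with a coefficient that is not small. The argument still closes when the error is required to decay faster than the growth that this coefficient allows. We apply this idea with the collapsing density well in the role of the potential.

We reverse time, so that the singularity is at $t=0$ and its width is $\lambda\sim t^{2/3}$. There are three time scales,
\[
\lambda^2\ll t\ll\lambda,
\]
namely the period of the phase of $u$, the collapse time, and the time that sound needs to cross the well. To leading order, $u$ is the instantaneous ground state of $-\Delta+n$, and the term $\Delta n$ in \eqref{Z0} is negligible. This gives \eqref{PN}.

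We first correct the profile to all orders in $\lambda$. Each order requires the solution of a nonlocal linear equation. We do not know its resonances, but we show that its solution operator is meromorphic in the order, so a resonance costs only powers of $\log\lambda$. The result is an approximate solution $(\tilde u,\tilde n,\tilde v)$ whose error vanishes to infinite order at $t=0$.

Next we take the exact solution that agrees with $(\tilde u,\tilde n,\tilde v)$ at a small time $t_*$. For one bubble, we write it as $(\psi+z,\tilde n+m,\tilde v+w)$, where $\psi$ is $\tilde u$ with a modulated phase. Let $\omega\sim\lambda^{-2}$ be the frequency of $\tilde u$. The terms of order at least two in the expansion of $E+\omega M$ are
\begin{equation}\label{F0}
\cF=\int|\nabla z|^2+(\tilde n+\omega)|z|^2+m\bigl(2\Re(\bar\psi z)+|z|^2\bigr)+\tfrac12m^2+\tfrac12|w|^2\,dx.
\end{equation}
Two facts are needed:
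\begin{itemize}
\item[(i)] $\cF$ varies at the rate $C/t$, and not at the much larger rate $\omega\sim t^{-4/3}$;
\item[(ii)] $\cF$ controls $(z,m,w)$, up to terms that are smaller in the bootstrap.
\end{itemize}

Item (i) follows from exact cancellations. The difficulty in (ii) is the coupling $m\Re(\bar\psi z)$. As $|\psi|\sim t^{-1}$, it cannot be absorbed by $\frac12m^2$. However, the continuity equation gives $m=-\nabla\cdot\zeta$, where $\zeta=\int_{t_*}^tw\,ds$ is the displacement of the ions. An integration by parts then yields
\[
\Bigl|\int m\Re(\bar\psi z)\,dx\Bigr|\lesssim t^{-1}\|\zeta\|_{L^2}\bigl(\|\nabla z\|_{L^2}+\lambda^{-1}\|z\|_{L^2}\bigr).
\]
If the error is at most $t^B$, then $t^{-1}\|\zeta\|_{L^2}\leq t^B/B$. Thus a large value of $B$ handles both the coupling term and the defect in (i). We are free to take $B$ large because the approximation has infinite order. We conclude with higher order estimates and the limit $t_*\to0$.

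\smallskip

\emph{Related work and followup questions.}

\smallskip

The construction of solutions from uniform estimates and compactness goes back to Merle \cite{Merle90} and Martel \cite{Martel}, and \cite{BLM} follows the version in \cite{CMM}. The shooting argument used in \cite{CMM,BLM} for the unstable direction is not needed here. The use of a high order approximation to overcome a polynomial loss is also well established; see \cite{BW,KMR,MRS}. The existence of the profile is due to Masselin \cite{Masselin1}. We include a proof in order to have all the properties that we use, and the idea of shooting between two resonant values of $P(0)$ comes from \cite{GM1,Masselin1}. The new ingredients are the expansion to all orders in the supersonic regime and the energy estimate with the displacement $\zeta$.

We do not prove that these solutions are stable, although the simulations in \cite{LPSSW} suggest that one profile is. Nor do we show that every radial solution of negative energy blows up in finite time. It would also be interesting to treat the vector-valued system of \cite{Zakharov}.

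\smallskip

\emph{Outline of the paper.}

\begin{itemize}
\item Section~\ref{S:notation} fixes notation and states the results that we quote.
\item Section~\ref{S:profile} constructs the collapse profile (Proposition~\ref{P:profile}).
\item Section~\ref{S:approx} constructs the approximate solution (Proposition~\ref{P:approx}).
\item Section~\ref{S:modulation} decomposes the exact solution and estimates the modulation parameters (Proposition~\ref{P:modulation}).
\item Section~\ref{S:bootstrap} proves bounds that are uniform in $t_*$ (Propositions~\ref{P:bootstrap} and~\ref{P:high}).
\item Section~\ref{S:proof} lets $t_*\to0$ and adjusts the energy, which proves Theorem~\ref{T}.
\end{itemize}

\section{Notation and preliminaries}\label{S:notation}

We set $\langle f,g\rangle=\Re\int f\bar g\,dx$, $\|f\|=\|f\|_{L^2}$, and $\Box=\partial_t^2-\Delta$. A quantity is $\cO(t^\infty)$ if it is bounded by $C_Bt^B$ for every $B$. Implicit constants never depend on the initial time $t_*$ introduced in Section~\ref{S:modulation}. We fix a smooth function $\chi$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

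The system \eqref{Z} is invariant under $(u,n,v)(t)\mapsto(\bar u,n,-v)(T-t)$. We will therefore construct solutions on an interval $(0,t_0]$ that blow up as $t\to0$.

We use the following local theory; see \cite{BC,GTV}, and \cite{MN} for uniqueness in the stated class.

\begin{proposition}\label{P:LWP}
Data in $H^1\times L^2\times L^2$ give rise to a unique maximal solution of \eqref{Z} in $C(I;H^1\times L^2\times L^2)$, with constant mass and energy. Its norm is unbounded near any finite endpoint of $I$. If the data belong to $H^\infty$, then the solution belongs to $C^\infty(I;H^\infty)$.
\end{proposition}

We also need the meromorphic Fredholm theorem; see \cite{GS} or \cite[Appendix~C]{DZ}.

\begin{lemma}\label{L:Fredholm}
Let $O\subset\C$ be open and connected, and let $X$ be a Banach space. Suppose $\mathcal M_1(\mu)$ is a holomorphic family of Fredholm operators on $X$, and $\mathcal M_0(\mu)$ is a meromorphic family of bounded operators with ranges in a fixed finite-dimensional space, for $\mu\in O$. If $\mathcal M_0+\mathcal M_1$ is invertible at one point, then its inverse is meromorphic on $O$.
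\end{lemma}

Let $\cS$ be the space of radial Schwartz functions on $\R^3$. For $a\in\R$, let $S^a$ be the space of smooth radial functions with $|\partial^\alpha f|\lesssim_\alpha\langle y\rangle^{a-|\alpha|}$ for all $\alpha$. An equivalent condition is $|\Lambda^kf|\lesssim_k\langle y\rangle^a$ for all $k$. If $X$ is a vector space, then $X[\ell]$ denotes the polynomials in a variable $\ell$ with coefficients in $X$.

\begin{lemma}\label{L:growth}
Let $c<a$, and let $f$ be a polynomial in $\ell$ with smooth radial coefficients. If $(\Lambda-c-\partial_\ell)f\in S^a[\ell]$, then $f\in S^a[\ell]$.
\end{lemma}

\begin{proof}
By descending induction on the power of $\ell$, it is enough to treat $(\Lambda-c)f=g\in S^a$. For $r\geq1$ we have
\[
f(r)=r^cf(1)+r^c\int_1^rs^{-c-1}g(s)\,ds=\cO(r^a).
\]
The bounds on $\Lambda^kf$ follow from $\Lambda f=cf+g$.
\end{proof}

\section{The collapse profile}\label{S:profile}

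\begin{proposition}[cf.\ \cite{Masselin1}]\label{P:profile}
There is a real solution $(P,N)\in\cS\times S^{-2}$ of \eqref{PN} such that $P$ is positive and radially decreasing, $\frac72<P(0)^2<11$, and
\begin{equation}\label{firstint}
(\Lambda+\tfrac32)(|y|^2N)=(\Lambda+1)(P^2)-P(0)^2.
\end{equation}
\end{proposition}

\begin{proof}
For functions of $r=|y|$, define
\[
\cT\sigma(r)=\sigma(r)-\tfrac12\int_0^1\sigma(sr)s^{\frac12}\,ds.
\]
Then $(\Lambda+\frac32)\cT\sigma=(\Lambda+1)\sigma$ and $\cT r^{2k}=\frac{4k+2}{4k+3}r^{2k}$. Moreover,
\begin{equation}\label{Tbd}
\tfrac23\sigma(r)\leq\cT\sigma(r)\leq\sigma(r)\quad\text{if $\sigma$ is nonnegative and nondecreasing on $[0,r]$.}
\end{equation}
Given $A\in[\frac72,11)$, we set $\beta=\frac67A-3\geq0$ and study
\begin{equation}\label{feq}
\Delta f=(\beta-Ar^{-2}g)f,\qquad g=\cT\sigma,\qquad\sigma=1-f^2,\qquad f(0)=1.
\end{equation}

\emph{Step 1: local solutions.} With $f=1+\eta$, the equation becomes
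\begin{equation}\label{etaeq}
(r^2\Delta-2A\cT)\eta=\beta r^2+\bigl[\beta r^2\eta+A\cT(\eta^2)+A\eta\,\cT(2\eta+\eta^2)\bigr].
\end{equation}
The operator on the left multiplies $r^{2k}$ by $\frac{4k+2}{4k+3}[k(4k+3)-2A]$, which exceeds $20$ for $k\geq3$. We look for
\[
\eta=-\tfrac12r^2+qr^4+\tilde\eta,\qquad q=\frac{33+5A}{40(11-A)},\qquad\tilde\eta=\sum_{k\geq3}\eta_kr^{2k}.
\]
By the choice of $\beta$ and $q$, the coefficients of $r^2$ and $r^4$ in \eqref{etaeq} agree for any $\tilde\eta$. The remaining coefficients give a fixed point problem for $\tilde\eta$.

We solve it in the Banach algebra of even power series with norm $\|\sum c_kr^{2k}\|_R=\sum|c_k|R^{2k}$, on which $\cT$ has norm at most $1$. Suppose $R\leq1$, $qR^2\leq1$, and $\|\tilde\eta\|_R\leq R^2$. Then $\|\eta\|_R\leq3R^2$, so the bracket in \eqref{etaeq} has norm $\cO(R^4)$ and Lipschitz constant $\cO(R^2)$, uniformly in $A$. Hence there is an absolute constant $R_0$ such that for $R\leq\min\{R_0,q^{-1/2}\}$ we obtain a solution with $\|\tilde\eta\|_R\lesssim R^4$. It depends continuously on $A$.

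For $r>0$, \eqref{feq} is the regular system of ordinary differential equations
\begin{equation}\label{ODE}
f''+\tfrac2rf'=(\beta-Ar^{-2}g)f,\qquad rg'+\tfrac32g=\sigma+r\sigma'.
\end{equation}
The solution continues as long as $f$ stays bounded, and it depends continuously on $A$.

\emph{Step 2: shooting.} Define
\begin{align*}
\mathcal A_+&=\{A:\ \text{for some $r>0$, $f>0$ on $[0,r]$ and $f'(r)>0$}\},\\
\mathcal A_-&=\{A:\ \text{for some $r>0$, $f'<0$ on $(0,r]$ and $f(r)=0$}\}.
\end{align*}
These sets are disjoint. They are relatively open in $[\frac72,11)$, where for $\mathcal A_-$ we use $f''(0)=-1$.

We claim that if $A\notin\mathcal A_+\cup\mathcal A_-$, then $f>0$ and $f'<0$ on $(0,\infty)$. Let $[0,r_*)$ be the largest interval on which $f$ exists and is positive. As $A\notin\mathcal A_+$, we have $f'\leq0$ there. Suppose $f'(r_1)=0$ with $0<r_1<r_*$. Then $f'$ has a maximum at $r_1$, so $f''(r_1)=0$ and $f'''(r_1)\leq0$. By \eqref{Tbd} and \eqref{ODE}, at $r_1$ we have $g>0$ and $rg'=\sigma-\frac32g\leq0$. Therefore
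\[
f'''(r_1)=Ar_1^{-3}\bigl(2g(r_1)-r_1g'(r_1)\bigr)f(r_1)>0,
\]
a contradiction. If $r_*$ were finite, we would have $f(r_*)=0$, and $f'(r_*)\neq0$ by uniqueness for linear equations. This would put $A$ in $\mathcal A_-$. The claim follows.

If $A$ is close to $11$, we may take $R=q^{-1/2}$ in Step~1, and $R$ is small. Then $f>0$ on $[0,R]$ and $f(R)=1+\frac12R^2+\cO(R^4)>f(0)$. Thus $A\in\mathcal A_+$.

Now let $A=\frac72$, so that $\beta=0$ and $(r^2f')'=-Agf$. By \eqref{Tbd}, $f'$ stays negative as long as $f$ is positive, so $A\notin\mathcal A_+$. Suppose also that $A\notin\mathcal A_-$. Then $f$ decreases to a limit $f_\infty\in[0,1)$. If $f_\infty>0$, then $(r^2f')'\leq-c<0$ for large $r$, which forces $f\to-\infty$. If $f_\infty=0$, then $(rf)''+Agr^{-2}(rf)=0$ with $Ag\geq2>\frac14$ for large $r$, and $f$ has a zero by Sturm comparison. Both cases are impossible, so $\frac72\in\mathcal A_-$.

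By connectedness, some $A\in(\frac72,11)$ belongs to neither set. We fix this value, and note that $\beta>0$.

\emph{Step 3: decay.} We have $0<f\leq1$ and $0\leq g\leq1$. With $\kappa=\sqrt{\beta/2}$, the function $F=rf$ satisfies $(F'+\kappa F)'\geq\kappa(F'+\kappa F)$ for large $r$. As $F$ grows at most linearly, we must have $F'+\kappa F\leq0$ there. Hence $f$ decays exponentially. By \eqref{ODE} and induction, so do all of its derivatives, and $\Lambda^kg$ is bounded for every $k$.

Set $P(y)=\sqrt A\,f(|y|/\sqrt\beta)$ and $N(y)=-A|y|^{-2}g(|y|/\sqrt\beta)$. These functions are smooth at the origin by Step~1. They satisfy \eqref{firstint} and the first equation in \eqref{PN}. The second equation follows by applying $|y|^{-2}\Lambda$ to \eqref{firstint}, since $\Delta=|y|^{-2}\Lambda(\Lambda+1)$ on radial functions.
\end{proof}

We now define
\[
H=-\Delta+1+N,
\]
and let $\Pi$ be the orthogonal projection of $L^2(\R^3;\C)$ onto $(\C P)^\perp$.

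\begin{corollary}\label{C:H}
There exist $c,C>0$ such that for all $f\in H^1(\R^3;\C)$,
\[
\langle Hf,f\rangle\geq c\|f\|_{H^1}^2-C\Bigl|\int fP\,dy\Bigr|^2.
\]
The operator $H^{-1}\Pi$, with values in $(\C P)^\perp$, is bounded from $H^k$ to $H^{k+2}$ and maps $\cS$ to $\cS$.
\end{corollary}

\begin{proof}
The essential spectrum of $H$ is $[1,\infty)$. Since $HP=0$ and $P>0$, zero is the lowest eigenvalue and is simple. This gives the inequality, and the Sobolev bound follows by elliptic regularity. If $Hf\in\cS$, then $f=(1-\Delta)^{-1}(Hf-Nf)$, and each use of this identity gains two powers of decay.
\end{proof}

\section{Approximate solution}\label{S:approx}

In this section we fix $b>0$ and $r_0\in(0,\frac14]$, and we set
\[
\lambda=(\tfrac32bt)^{\frac23},\qquad y=x/\lambda,\qquad\ell=\log\lambda,\qquad D=\lambda\partial_\lambda-\Lambda.
\]
On functions of $(\lambda,y)$ we have $\partial_t=b\lambda^{-3/2}D$, that is, $t\partial_t=\frac23D$. Our aim is the following description of a single bubble.

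\begin{proposition}\label{P:approx}
There exist $t_1>0$, a smooth function $\omega:(0,t_1]\to\R$, and smooth radial functions $\Phi:(0,t_1]\times\R^3\to\C$ and $\nu:(0,t_1]\times\R^3\to\R$, supported in $|x|\leq2r_0$ and $|x|\leq3r_0$ respectively, with the following properties.
\begin{itemize}
\item[(i)] $\Box\nu=\Delta|\Phi|^2$, and $i\partial_t\Phi+\Delta\Phi-(\omega+\nu)\Phi=\cO(t^\infty)$ in every $H^k$.
\item[(ii)] $\Phi=b\lambda^{-3/2}U(\lambda,y)$, where $U-P=\cO(t^{1/3})$ and $\lambda\partial_\lambda U=\cO(1)$ in $\cS$. Moreover, $\lambda^2\omega\to1$ as $t\to0$, and $|\dot\omega|\lesssim t^{-7/3}$.
\item[(iii)] The $H^k$ norms of $\nu$ and $\partial_t\nu$ are bounded by powers of $t^{-1}$. With $\nu_0=\lambda^{-2}N(y)$,
\[
\|\nu-\nu_0\|\lesssim t^{-\frac14},\qquad\|\nu-\nu_0\|_{L^\infty}\lesssim t^{-\frac34},\qquad\|\partial_t\nu\|_{L^\infty}\lesssim t^{-\frac73}.
\]
\item[(iv)] On $\{x\neq0\}$, both $\nu$ and $\partial_t\nu$ extend continuously to $t=0$, and $|x|^2\nu(0,x)\to-\frac23P(0)^2$ as $x\to0$.
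\end{itemize}
\end{proposition}

To prepare for the proof, we substitute
\[
u=e^{i\theta}b\lambda^{-\frac32}(R+ib\lambda^{\frac12}I),\qquad n=\lambda^{-2}W,\qquad\dot\theta=\lambda^{-2}\Omega
\]
into \eqref{Z0}. Here $R,I,W$ are real functions of $(\lambda,y)$, and $\Omega$ is a real function of $\lambda$. We obtain
\begin{equation}\label{sys}
\begin{aligned}
(-\Delta+\Omega+W)R&=-b^2\lambda(D-1)I,\\
(-\Delta+\Omega+W)I&=(D-\tfrac32)R,\\
(D-2)(D-\tfrac72)W&=\Delta(R^2+b^2\lambda I^2)+b^{-2}\lambda\Delta W.
\end{aligned}
\end{equation}
The linearization of \eqref{sys} at the profile involves the operators
\[
\Gamma(\mu)=(\Lambda+2-\mu)(\Lambda+\tfrac72-\mu),\qquad\cK W=-2\Delta\bigl(P\,H^{-1}\Pi(PW)\bigr).
\]
If $W$ is smooth and radial, and each of its derivatives grows at most polynomially, then $\cK W\in\cS$ by Corollary~\ref{C:H}.

\begin{lemma}\label{L:linear}
Let $j\geq1$. For every real $G\in S^{j-7/4}[\ell]$ there exists a real $W\in S^{j-7/4}[\ell]$ such that
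\begin{equation}\label{lineq}
\Gamma(j+\partial_\ell)W-\cK W=G.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} Integrating outward in $|y|$, we solve $\Gamma(j+\partial_\ell)W'=(1-\chi(|y|))G$ with $W'=0$ for $|y|\leq1$. Two applications of Lemma~\ref{L:growth} give $W'\in S^{j-7/4}[\ell]$. The equation for $W-W'$ has right side $\chi(|y|)G+\cK W'$. We may therefore assume $G=\sum_sG_s\ell^s$ with $G_s\in\cS$.

\emph{Step 2: a right inverse for $\Gamma(\mu)$.} Let $k\geq\max\{120,2j+2\}$. We work with complex radial functions, and we set $Y^k=\langle y\rangle^kH^k$. For $f\in H^k$, let $f^\sharp$ be $f$ minus its Taylor polynomial of degree $k-3$ at the origin. For $\Re a>3-k$, define
\[
J_af(y)=\sum_{|\alpha|\leq k-3}\frac{\partial^\alpha f(0)\,y^\alpha}{\alpha!\,(a+|\alpha|)}+\int_0^1\tau^{a-1}f^\sharp(\tau y)\,d\tau.
\]
By Sobolev embedding, $|\partial^\alpha f^\sharp(y)|\lesssim\|f\|_{H^k}|y|^{k-2-|\alpha|}$ for $|\alpha|\leq k-2$, and the integral obeys the same bounds. For $|\alpha|\in\{k-1,k\}$, Minkowski's inequality gives
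\begin{equation}\label{Mink}
\|\partial^\alpha J_af\|\leq(\Re a+|\alpha|-\tfrac32)^{-1}\|\partial^\alpha f\|.
\end{equation}
Thus the integral defines a holomorphic family of operators from $H^k$ to $Y^k$, and $(\Lambda+a)J_af=f$. When $\Re a>\frac32$, we simply have $J_af=\int_0^1\tau^{a-1}f(\tau\,\cdot)\,d\tau$, and $J_a$ has norm at most $(\Re a-\frac32)^{-1}$ on $H^k$.

On the half-plane $O_k=\{\Re\mu<k/2\}$, set
\[
\mathcal B(\mu)=\tfrac23(J_{2-\mu}-J_{\frac72-\mu}),\qtq{so that}\Gamma(\mu)\mathcal B(\mu)f=f.
\]
We split $\mathcal B=\mathcal B_0+\mathcal B_1$ into the polynomial part and the integral part. By \eqref{Mink} and $P^2\leq11$,
\begin{equation}\label{half}
\|2P^2\partial^\alpha\mathcal B_1(\mu)f\|\leq22\cdot\tfrac8{3k}\|\partial^\alpha f\|\leq\tfrac12\|\partial^\alpha f\|\qtq{for}|\alpha|=k.
\end{equation}

\emph{Step 3: the Fredholm property.} Let $W\in Y^k$ and $Q=-H^{-1}\Pi(PW)\in H^{k+2}$. Then $\Delta Q=(1+N)Q+\Pi(PW)$, so
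\[
\cK W=2P^2W+2\bigl[P(\Pi-1)(PW)+(1+N)PQ+2\nabla P\cdot\nabla Q+Q\Delta P\bigr].
\]
The bracket is a compact operator from $Y^k$ to $H^k$, by Rellich's theorem and the decay of $P$. For the same reason, $W\mapsto P^2W$ and $W\mapsto[\partial^\alpha,P^2]W$ with $|\alpha|=k$ are compact from $Y^k$ to $L^2$. Together with \eqref{half}, this shows that for fixed $\mu\in O_k$ and all $\vartheta\in[0,1]$,
\[
\|f\|_{H^k}\lesssim\|f-\vartheta\cK\mathcal B_1(\mu)f\|_{H^k}+\|\mathcal Cf\|,
\]
where $\mathcal C$ is a compact operator from $H^k$ to a product of copies of $L^2$. Hence each $1-\vartheta\cK\mathcal B_1(\mu)$ has closed range and finite-dimensional kernel. The index does not depend on $\vartheta$, so $1-\cK\mathcal B_1(\mu)$ is Fredholm on $H^k$.

For $\Re\mu$ sufficiently negative, $1-\cK\mathcal B(\mu)$ is invertible by a Neumann series. By Lemma~\ref{L:Fredholm},
\[
\mathcal G(\mu):=\mathcal B(\mu)[1-\cK\mathcal B(\mu)]^{-1}:H^k\to Y^k
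\]
is meromorphic on $O_k$, and $(\Gamma(\mu)-\cK)\mathcal G(\mu)f=f$. The function $\mathcal G(\mu)G_s$ does not depend on $k$. Indeed, this holds for very negative $\Re\mu$ by the Neumann series, and then for all $\mu$ by analytic continuation.

\emph{Step 4: residues.} Define
\[
W=\Res_{\mu=j}\ e^{(\mu-j)\ell}\sum_s\frac{s!}{(\mu-j)^{s+1}}\,\mathcal G(\mu)G_s.
\]
This is a polynomial in $\ell$ whose coefficients lie in $Y^k$ for all large $k$. Under the residue, $j+\partial_\ell$ acts as multiplication by $\mu$, so $W$ solves \eqref{lineq}. The coefficients are smooth with polynomially bounded derivatives. Hence $\cK W\in\cS[\ell]$, and Lemma~\ref{L:growth} gives $W\in S^{j-7/4}[\ell]$. We finish by taking the real part.
\end{proof}

\begin{lemma}\label{L:formal}
The system \eqref{sys} has a real formal solution
\[
(R,I,W,\Omega)=\sum_{j\geq0}\lambda^j(R_j,I_j,W_j,\Omega_j)
\]
with $R_j,I_j\in\cS[\ell]$, $W_j\in S^{j-7/4}[\ell]$, and $\Omega_j\in\R[\ell]$. Moreover, $(R_0,W_0,\Omega_0)=(P,N,1)$, and $I_0$ is independent of $\ell$.
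\end{lemma}

\begin{proof}
The operator $\Lambda+\frac32$ is antisymmetric, so we can solve $HI_0=-(\Lambda+\frac32)P$ in $\cS$. Together with \eqref{PN}, this settles order zero.

Let $j\geq1$. On the coefficient of $\lambda^j$, the operator $D$ acts as $j+\partial_\ell-\Lambda$. The equations at this order are
\begin{align}
HR_j+(\Omega_j+W_j)P&=F_j,\label{o1}\\
HI_j+(\Omega_j+W_j)I_0-(j+\partial_\ell-\Lambda-\tfrac32)R_j&=F_j',\label{o2}\\
\Gamma(j+\partial_\ell)W_j-2\Delta(PR_j)&=F_j''+b^{-2}\Delta W_{j-1},\label{o3}
\end{align}
where $F_j,F_j',F_j''\in\cS[\ell]$ are determined by the lower orders. As $j+\partial_\ell$ is invertible on $\R[\ell]$, we may define $c_j\in\R[\ell]$ by
\begin{equation}\label{cj}
\|P\|^2(j+\partial_\ell)c_j=\langle F_j,I_0\rangle-\langle F_j',P\rangle.
\end{equation}
For any $W_j$, equation \eqref{o1} is solved by
\[
R_j=c_jP+H^{-1}\Pi(F_j-PW_j),\qquad\Omega_j=\|P\|^{-2}\langle F_j-PW_j,P\rangle.
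\]
With this choice \eqref{o3} takes the form \eqref{lineq}, and Lemma~\ref{L:linear} provides $W_j$.

It remains to check the solvability condition for \eqref{o2}. By \eqref{o1} and the equation for $I_0$,
\[
\langle(\Omega_j+W_j)I_0,P\rangle=\langle F_j-HR_j,I_0\rangle=\langle F_j,I_0\rangle-\langle(\Lambda+\tfrac32)R_j,P\rangle.
\]
The pairing of \eqref{o2} with $P$ therefore reduces to \eqref{cj}. Thus \eqref{o2} has a solution $I_j\in\cS[\ell]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:approx}]
We take $t_1\leq r_0$ so small that $\lambda(t_1)\leq r_0$.

\emph{Step 1: summation.} Borel's lemma gives a smooth $\cS$-valued function $U(\lambda)$ such that for all $k$ and $J$,
\begin{equation}\label{Borel}
(\lambda\partial_\lambda)^k\Bigl[U-\sum_{j\leq J}\lambda^j(R_j+ib\lambda^{\frac12}I_j)\Bigr]=\cO(\lambda^{J+\frac12})\qtq{in}\cS.
\end{equation}
Multiplication by $\chi(\lambda|y|/r_0)$ preserves \eqref{Borel}, so we may assume $U=0$ for $|x|\geq2r_0$. We choose a real function $\Omega(\lambda)$ asymptotic to $\sum\lambda^j\Omega_j$ in the same sense. Then $\Phi=b\lambda^{-3/2}U$ and $\omega=\lambda^{-2}\Omega$ satisfy (ii).

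The density needs more care, because $W_j$ may grow in $y$. Set $d=\lambda+|x|$. Let $\cZ^a$ be the class of smooth functions on $(0,t_1]\times\{|x|\leq2\}$ such that
\[
|(t\partial_t)^k\partial_x^\alpha f|\leq C_{k,\alpha}\,t^{-\frac14}d^{\,a-|\alpha|}\qtq{for all}k,\alpha.
\]
We refer to the best constants as seminorms. Since $d\sim\lambda\langle y\rangle$ and $\lambda^{-1/4}|\ell|^C\lesssim t^{-1/4}$, we have
\[
\nu_j:=\lambda^{j-2}W_j\in\cZ^{j-\frac74}.
\]
Let $\rho_j$ be $b^2\lambda^{j-3}$ times the coefficient of $\lambda^j$ in $R^2+b^2\lambda I^2$. Then $\rho_j\in\cZ^{j-3}$, and $|\Phi|^2-\sum_{j\leq J}\rho_j\in\cZ^{J-3}$ by \eqref{Borel}. With $\nu_{-1}=0$, the last equation in \eqref{sys} says that
\begin{equation}\label{nurec}
\partial_t^2\nu_j=\Delta\nu_{j-1}+\Delta\rho_j\in\cZ^{j-5}.
\end{equation}

For $\delta_j\in(0,r_0]$, let $\chi_j=\chi(\lambda/\delta_j)\chi(|x|/\delta_j)$. On the support of $\chi_j$ we have $d\leq4\delta_j\leq1$. On the support of $\partial_t\chi_j$ we also have $\lambda\sim d$, and so $t^{-2}\sim d^{-3}$. Using \eqref{nurec}, we see that $\chi_j\nu_j$ and $\Box(\chi_j\nu_j)$ are bounded in $\cZ^{j-5}$ uniformly in $\delta_j$. Their seminorms in $\cZ^{j-6}$ are therefore $\cO(\delta_j)$. We choose $\delta_j\to0$ so that these seminorms are at most $2^{-j}$ whenever $k+|\alpha|\leq j$, and we define
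\[
\nu^\sharp=\sum_{j\geq0}\chi_j\nu_j.
\]
The sum is locally finite for $t>0$. The functions $(1-\chi_j)\nu_j$ and $\Box[(1-\chi_j)\nu_j]$ belong to $\cZ^{j-5}$ and vanish for $d<\delta_j$, so they belong to every $\cZ^a$. Consequently, for every $J\geq0$,
\begin{equation}\label{tails}
\nu^\sharp-\sum_{j\leq J}\nu_j\in\cZ^{J-\frac34},\qquad\Box\Bigl(\nu^\sharp-\sum_{j\leq J}\nu_j\Bigr)\in\cZ^{J-4}.
\end{equation}

\emph{Step 2: the wave equation.} Set $F=\Delta|\Phi|^2-\Box\nu^\sharp$, which is supported in $|x|\leq2r_0$. By \eqref{nurec}, $\Box\sum_{j\leq J}\nu_j=\Delta\sum_{j\leq J}\rho_j-\Delta\nu_J$. With \eqref{tails}, this gives $F\in\cZ^{J-5}$ for every $J$. In particular, $F\in L^1_tH^k_x$ for all $k$. We solve $\Box\nu^\flat=F$ with zero data at $t=0$:
\[
\nu^\flat(t,x)=\frac1{4\pi}\int_0^t(t-s)\int_{\mathbb S^2}F(s,x+(t-s)e)\,de\,ds.
\]
This function is supported in $|x|\leq3r_0$. In the integral we have $\lambda(s)+|x+(t-s)e|\lesssim\lambda(t)+|x|$, because $t\lesssim\lambda(t)$. Hence
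\begin{equation}\label{flat}
|\partial_x^\alpha\nu^\flat|+|\partial_t\partial_x^\alpha\nu^\flat|\lesssim_{\alpha,J}d^J\qtq{for all}\alpha,J.
\end{equation}
We set $\nu=\nu^\sharp+\nu^\flat$, so that $\Box\nu=\Delta|\Phi|^2$. Item (iii) follows from \eqref{flat}, the case $J=0$ of \eqref{tails}, and $N\in S^{-2}$.

\emph{Step 3: the Schr\"odinger equation.} For any $J$, the error in (i) equals
\[
b\lambda^{-\frac72}\Bigl[ib\lambda^{\frac12}(D-\tfrac32)U-\Bigl(-\Delta_y+\Omega+\sum_{j\leq J}\lambda^jW_j\Bigr)U\Bigr]-\Bigl(\nu-\sum_{j\leq J}\nu_j\Bigr)\Phi.
\]
The bracket is $\cO(\lambda^J)$ in $\cS$, by Lemma~\ref{L:formal} and \eqref{Borel}. The last term is $\cO(t^{-1/4}\lambda^{J-1-k})$ in $H^k$, by \eqref{tails}, \eqref{flat}, and the rapid decay of $U$. As $J$ is arbitrary, (i) follows.

\emph{Step 4: the trace at $t=0$.} The wave equation gives $|\partial_t^2\nu|\lesssim t^{-1/4}|x|^{-5}$. This is integrable in $t$, so $\nu$ and $\partial_t\nu$ extend as claimed. For small $x$, we apply Taylor's formula at time $\tau=|x|^2$, and then \eqref{tails} and \eqref{flat}:
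\begin{align*}
\nu(0,x)&=(\nu-t\partial_t\nu)(\tau,x)+\cO(\tau^{\frac74}|x|^{-5})\\
&=(\nu_0-t\partial_t\nu_0)(\tau,x)+\cO(|x|^{-\frac32}).
\end{align*}
By \eqref{firstint},
\[
|x|^2(\nu_0-t\partial_t\nu_0)=\tfrac23\bigl[(\Lambda+1)(P^2)(y)-P(0)^2\bigr].
\]
At time $\tau$ we have $|y|\sim|x|^{-1/3}\to\infty$, which proves (iv).
\end{proof}

\section{Modulated solution}\label{S:modulation}

Let $x_p$, $M_p$, and $b_p$ be as in Theorem~\ref{T}, and now set $\lambda_p=(\frac32b_pt)^{2/3}$. Choose $r_0\leq\frac14$ so that the balls $B(x_p,4r_0)$ are disjoint. Let $(\Phi_p,\nu^p,\omega_p)$ be given by Proposition~\ref{P:approx} with $b=b_p$, translated to $x_p$. Let $\theta_p$ be a primitive of $\omega_p$.

To adjust the energy later, we also fix a real $h\in C_c^\infty(\R^3\setminus\{x_1,\dots,x_K\})$. Let $n^h$ solve $\Box n^h=0$ with data $(h,0)$ at $t=0$. We define
\begin{equation}\label{tilde}
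\tilde u=\sum_pe^{i\theta_p}\Phi_p,\qquad\tilde n=\sum_p\nu^p+n^h,\qquad\tilde v=\nabla(-\Delta)^{-1}\partial_t\tilde n.
\end{equation}
Here $\tilde v(t)\in H^\infty$, since $\partial_t\tilde n(t)\in C_c^\infty(\R^3)$. The triple $(\tilde u,\tilde n,\tilde v)$ solves the last two equations of \eqref{Z} exactly. For small $t$, the wave $n^h$ vanishes on a fixed neighborhood of each $x_p$. Therefore
\[
\cE_p:=i\partial_t\Phi_p+\Delta\Phi_p-(\omega_p+\tilde n)\Phi_p=\cO(t^\infty)\quad\text{in every }H^k.
\]

Take smooth real functions with $\sum_{p=0}^K\kappa_p^2=1$, such that for $p\geq1$ the function $\kappa_p$ equals $1$ on $B(x_p,2r_0)$ and is supported in $B(x_p,3r_0)$. With $\omega_0=t^{-4/3}$, we set
\[
\omega(t,x)=\sum_{p=0}^K\kappa_p(x)^2\omega_p(t),\qquad L=-\Delta+\tilde n+\omega.
\]
All other sums over $p$ run from $1$ to $K$ unless we indicate otherwise.

Let $0<t_*<t_0$, where $t_0$ is small and independent of $t_*$. Let $(u,n,v)$ be the $H^\infty$ solution of \eqref{Z} that equals $(\tilde u,\tilde n,\tilde v)$ at time $t_*$. As long as it exists and the integrals below are nonzero, we define smooth functions $\gamma_p$ by
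\[
\theta_p+\gamma_p=\arg\int u\bar\Phi_p\,dx,\qquad\gamma_p(t_*)=0.
\]
We write
\[
(\psi_p,\psi_p',e_p)=e^{i(\theta_p+\gamma_p)}(\Phi_p,\partial_t\Phi_p,\cE_p),
\]
and we denote the sums of these functions over $p$ by $\psi$, $\psi'$, and $e$. Finally, we set
\[
(z,m,w)=(u-\psi,\,n-\tilde n,\,v-\tilde v),\qquad\zeta(t)=\int_{t_*}^tw(s)\,ds,\qquad a_p=\langle z,\psi_p\rangle,
\]
and
\[
\|z\|_*^2=\|\nabla z\|^2+t^{-\frac43}\|z\|^2,\qquad\cN^2=\|z\|_*^2+\|m\|^2+\|w\|^2+t^{-2}\|\zeta\|^2.
\]
The quantities $z,m,w,\zeta,a_p$ all vanish at $t_*$.

The definition of $\gamma_p$ gives
\begin{equation}\label{orth}
\langle z,i\psi_p\rangle=0.
\end{equation}
Since $\omega=\omega_p$ on the support of $\Phi_p$, we have
\begin{equation}\label{psieq}
L\psi_p=i\psi_p'-e_p,\qquad\partial_t\psi_p=i(\omega+\dot\gamma_p)\psi_p+\psi_p'.
\end{equation}
The $\Phi_p$ have disjoint supports, so $|\psi|=|\tilde u|$. With $Y=Lz+mu$, the remainder therefore satisfies
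\begin{gather}
i\partial_tz=Y-\omega z+\sum_p\dot\gamma_p\psi_p-e,\label{zeq}\\
\partial_tm+\nabla\cdot w=0,\qquad\partial_tw+\nabla\bigl(m+2\Re(\bar\psi z)+|z|^2\bigr)=0.\label{meq}
\end{gather}
In particular, $m=-\nabla\cdot\zeta$.

\begin{proposition}\label{P:modulation}
Let $t_0$ be sufficiently small. At any time $t\in[t_*,t_0]$ at which the decomposition is defined and $\cN\leq1$, we have $|\int u\bar\Phi_p\,dx|\geq\frac12M_p$ and
\begin{gather}
\Bigl|\int mz\bar\psi_p\,dx\Bigr|+t\Bigl|\int mz\overline{\psi_p'}\,dx\Bigr|\lesssim t^{-1}\|\zeta\|\,\|z\|_*,\label{couple}\\
|\dot\gamma_p|\lesssim t^{-\frac23}\cN+\cO(t^\infty),\qquad|\dot a_p|\lesssim\cN^2+\cO(t^\infty).\label{param}
\end{gather}
In particular, the solution and its decomposition continue in $[t_*,t_0]$ as long as $\cN\leq1$.
\end{proposition}

\begin{proof}
We have $|\int u\bar\Phi_p\,dx|=\|\psi_p\|^2+a_p$. Here $\|\psi_p\|^2\to M_p$ as $t\to0$, and $|a_p|\lesssim\|z\|\leq t^{2/3}$. This proves the lower bound, and the statement on continuation follows from Proposition~\ref{P:LWP}.

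By Proposition~\ref{P:approx}(ii), both $f=\psi_p$ and $f=t\psi_p'$ satisfy
\begin{equation}\label{psibd}
\|f\|+t^{\frac23}\|\nabla f\|\lesssim1,\qquad\|f\|_{L^\infty}+t^{\frac23}\|\nabla f\|_{L^\infty}\lesssim t^{-1}.
\end{equation}
Since $\int mz\bar f\,dx=\int\zeta\cdot\nabla(z\bar f)\,dx$, we obtain \eqref{couple}. In the same way,
\begin{equation}\label{mpsi}
\Bigl|\int m|\psi_p|^2\,dx\Bigr|\lesssim t^{-\frac53}\|\zeta\|\leq t^{-\frac23}\cN.
\end{equation}

Next, \eqref{psieq} gives
\begin{equation}\label{Ypsi}
\begin{aligned}
\langle Y,\psi_p\rangle&=\langle z,i\psi_p'-e_p\rangle+\langle mu,\psi_p\rangle,\\
\langle Y,i\psi_p\rangle&=-\langle z,\psi_p'+ie_p\rangle+\langle mz,i\psi_p\rangle.
\end{aligned}
\end{equation}
We differentiate \eqref{orth} and $a_p$, using \eqref{psieq}, \eqref{zeq}, and \eqref{Ypsi}. The terms containing $\omega$ or $\psi_p'$ drop out, and we find
\begin{align*}
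(\|\psi_p\|^2+a_p)\dot\gamma_p&=-\langle mu,\psi_p\rangle+\langle u,e_p\rangle,\\
\dot a_p&=\langle mz,i\psi_p\rangle+\langle\psi_p-z,ie_p\rangle.
\end{align*}
Now \eqref{param} follows from \eqref{couple} and \eqref{mpsi}.
\end{proof}

\section{Bootstrap argument}\label{S:bootstrap}

We keep the notation of Section~\ref{S:modulation}, and we first estimate the remainder in the energy space.

\begin{proposition}\label{P:bootstrap}
There exists $t_0>0$ such that for every $t_*\in(0,t_0)$, the solution and its decomposition exist on $[t_*,t_0]$, and
\[
\cN(t)+\sum_p|\gamma_p(t)|=\cO(t^\infty)\quad\text{uniformly in }t_*.
\]
\end{proposition}

\begin{proof}
We use the functional \eqref{F0}, that is,
\[
\cF=\langle Lz,z\rangle+2\langle mz,\psi\rangle+\int m|z|^2\,dx+\tfrac12\|m\|^2+\tfrac12\|w\|^2.
\]
In the first two steps we assume that $\cN\leq1$ and that $t$ is small.

\emph{Step 1: lower bound.} As $\sum_{p=0}^K\kappa_p^2=1$,
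\[
\langle Lz,z\rangle=\sum_{p=0}^K\int|\nabla(\kappa_pz)|^2+(\tilde n+\omega_p)|\kappa_pz|^2-|\nabla\kappa_p|^2|z|^2\,dx.
\]
By Proposition~\ref{P:approx}, $\tilde n=o(t^{-4/3})$ on the support of $\kappa_0$. For $p\geq1$, on the support of $\kappa_p$ we have
\[
\tilde n+\omega_p=\lambda_p^{-2}\bigl[1+N\bigl(\tfrac{x-x_p}{\lambda_p}\bigr)\bigr]+o(t^{-\frac43}).
\]
Moreover, $\kappa_pb_p\lambda_p^{-3/2}P(\frac{x-x_p}{\lambda_p})-\bar\Phi_p\to0$ in $L^2$, and $|\int z\bar\Phi_p\,dx|=|a_p|$ by \eqref{orth}. Applying Corollary~\ref{C:H} to rescalings of $\kappa_pz$, we get
\[
\langle Lz,z\rangle\geq c\|z\|_*^2-Ct^{-\frac43}\sum_pa_p^2.
\]
We bound $\langle mz,\psi\rangle$ by \eqref{couple} and Young's inequality. The cubic term is at most $\|m\|\|z\|_{L^4}^2\lesssim\cN^3$. Thus
\begin{equation}\label{lower}
c\,\cN^2\leq\cF+C\Bigl[t^{-2}\|\zeta\|^2+t^{-\frac43}\sum_pa_p^2+\cN^3\Bigr].
\end{equation}

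\emph{Step 2: time derivative.} The contributions of $\partial_tm$ and $\partial_tw$ cancel by \eqref{meq}. Hence
\[
\dot\cF=\int\partial_t(\tilde n+\omega)|z|^2\,dx+2\langle Y,\partial_tz\rangle+2\langle mz,\partial_t\psi\rangle.
\]
By \eqref{zeq}, the definition of $Y$, and \eqref{psieq},
\begin{align*}
\langle Y,\partial_tz\rangle&=\langle Y,i\omega z\rangle-\sum_p\dot\gamma_p\langle Y,i\psi_p\rangle+\langle Y,ie\rangle,\\
\langle Y,i\omega z\rangle&=\langle\nabla z,iz\nabla\omega\rangle-\langle mz,i\omega\psi\rangle,\\
\langle mz,\partial_t\psi\rangle&=\langle mz,i\omega\psi\rangle+\sum_p\dot\gamma_p\langle mz,i\psi_p\rangle+\langle mz,\psi'\rangle.
\end{align*}
The large term $\langle mz,i\omega\psi\rangle$ cancels. Using \eqref{Ypsi}, we arrive at
\begin{align}
\dot\cF&=\int\partial_t(\tilde n+\omega)|z|^2\,dx+2\langle\nabla z,iz\nabla\omega\rangle+2\langle mz,\psi'\rangle\label{dF1}\\
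&\quad+2\sum_p\dot\gamma_p\langle z,\psi_p'+ie_p\rangle+2\langle Y,ie\rangle.\label{dF2}
\end{align}

We have $\|z\|\leq t^{2/3}\cN$, $|\partial_t(\tilde n+\omega)|\lesssim t^{-7/3}$, and $|\nabla\omega|\lesssim t^{-4/3}$. With \eqref{couple}, these bounds show that the right side of \eqref{dF1} is $\cO(t^{-1}\cN^2)$. In \eqref{dF2}, the terms containing $e_p$ or $e$ are $\cO(t^\infty)$. For the remaining term, \eqref{param} and \eqref{psibd} give
\[
|\dot\gamma_p\langle z,\psi_p'\rangle|\lesssim t^{-\frac23}\cN\cdot t^{\frac23}\cN\cdot t^{-1}+\cO(t^\infty).
\]
We conclude that
\begin{equation}\label{upper}
|\dot\cF|\leq Ct^{-1}\cN^2+\cO(t^\infty).
\end{equation}

\emph{Step 3: continuity argument.} Let $B\geq1$, and suppose that $\cN(t)\leq t^B$ on an interval $[t_*,t']$. We integrate \eqref{upper}, \eqref{param}, and $\partial_t\zeta=w$ from $t_*$ to obtain
\[
|\cF|\leq\tfrac CBt^{2B}+\cO(t^\infty),\qquad|a_p|\leq Ct^{2B+1}+\cO(t^\infty),\qquad t^{-1}\|\zeta\|\leq\tfrac1Bt^B.
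\]
By \eqref{lower}, it follows that
\[
\cN(t)^2\leq C_1(B^{-1}+t^B)\,t^{2B}+\cO(t^\infty),
\]
with $C_1$ independent of $B$ and $t_*$. If $B\geq8C_1$, the right side is at most $\frac14t^{2B}$ for $t\leq\tau_B$, where $\tau_B\in(0,1)$ does not depend on $t_*$. Since $\cN(t_*)=0$, continuity and Proposition~\ref{P:modulation} yield $\cN\leq t^B$ on $[t_*,\tau_B]$.

We fix one such $B$ and set $t_0=\tau_B$. Let $B'>B$. For $t\leq\tau_{B'}$ we have $\cN\leq t^{B'}$, and for larger $t\leq t_0$ we have $\cN\leq1\leq(t/\tau_{B'})^{B'}$. Thus $\cN=\cO(t^\infty)$. The bound on $\gamma_p$ follows from \eqref{param}.
\end{proof}

Since the phases $\gamma_p$ are negligible, we can now drop the modulation. We set
\[
\xi=u-\tilde u,\qquad X_k=\|\xi\|_{H^{k+1}}+\|m\|_{H^k}+\|w\|_{H^k}.
\]

\begin{proposition}\label{P:high}
After decreasing $t_0$ once more, we have $X_k=\cO(t^\infty)$ on $[t_*,t_0]$ for every $k\geq0$, uniformly in $t_*$.
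\end{proposition}

\begin{proof}
The case $k=0$ follows from Proposition~\ref{P:bootstrap}. We claim that if $k\geq3$ and $X_{k-1}=\cO(t^\infty)$ on $[t_*,t']$, then $X_k=\cO(t^\infty)$ there, with constants independent of $t_*$ and $t'$.

The claim implies the proposition. Indeed, on any interval $[t_*,t']$ on which $X_3\leq1$, interpolation gives $X_2\lesssim X_0^{1/3}=\cO(t^\infty)$. The claim then improves the bound to $X_3\leq\frac12$ if $t_0$ is small. Thus $X_3=\cO(t^\infty)$ on $[t_*,t_0]$, and larger $k$ follow by induction.

To prove the claim, we write
\[
i\partial_t\xi+\Delta\xi=G+G',\qquad G=mu,\qquad G'=\tilde n\xi-\sum_pe^{i\theta_p}\cE_p,
\]
and $\partial_tw+\nabla(m+q)=0$, where $q=2\Re(\overline{\tilde u}\xi)+|\xi|^2$. For $|\alpha|=k$, we denote $\partial^\alpha$ by a subscript and define
\[
\cF_\alpha=\|\nabla\xi_\alpha\|^2+\tfrac12\|m_\alpha\|^2+\tfrac12\|w_\alpha\|^2+2\langle G_\alpha,\xi_\alpha\rangle.
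\]
A direct computation gives
\begin{align}
\dot\cF_\alpha&=2\langle\Delta\xi_\alpha-G_\alpha,iG'_\alpha\rangle+2\langle\partial^\alpha(m\,\partial_tu),\xi_\alpha\rangle\label{h1}\\
&\quad+2\langle\partial^\alpha(u\,\partial_tm),\xi_\alpha\rangle-\langle\partial_tm_\alpha,q_\alpha\rangle.\label{h2}
\end{align}
The Sobolev norms of $\tilde u$, $\partial_t\tilde u$, and $\tilde n$ are bounded by powers of $t^{-1}$, and $H^{k-1}$ is an algebra. By hypothesis, $\|\xi\|_{H^k}+\|m\|_{H^{k-1}}=\cO(t^\infty)$. It follows that $\|G'\|_{H^k}=\cO(t^\infty)$ and
\[
\|G\|_{H^k}+\|m\,\partial_t\tilde u\|_{H^k}+\|\partial_t\xi\|_{H^{k-1}}\lesssim t^{-C}(1+X_k).
\]

Two terms in \eqref{h1} need an integration by parts. Since $\tilde n$ is real,
\[
|\langle\Delta\xi_\alpha,i\partial^\alpha(\tilde n\xi)\rangle|=|\langle\nabla\xi_\alpha,i[\nabla\partial^\alpha,\tilde n]\xi\rangle|\lesssim t^{-C}X_k\|\xi\|_{H^k}.
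\]
In addition,
\[
|\langle\partial^\alpha(m\,\partial_t\xi),\xi_\alpha\rangle|\lesssim\|m\|_{H^{k-1}}\|\partial_t\xi\|_{H^{k-1}}\|\xi\|_{H^{k+1}}.
\]
Thus the right side of \eqref{h1} is $\cO(t^\infty)(1+X_k^2)$.

In \eqref{h2}, write $\partial^\alpha(u\,\partial_tm)=u\,\partial_tm_\alpha+r_1$ and $q_\alpha=2\Re(\bar u\xi_\alpha)+r_2$. The leading terms cancel, which leaves $2\langle r_1,\xi_\alpha\rangle-\langle w_\alpha,\nabla r_2\rangle$. By the Leibniz rule,
\[
\|r_1\|\lesssim\|\nabla u\|_{H^{k-1}}\|\partial_tm\|_{H^{k-1}}\lesssim t^{-C}X_k,\qquad\|\nabla r_2\|\lesssim t^{-C}\|\xi\|_{H^k}+\|\xi\|_{H^k}^2.
\]
Hence $|\dot\cF_\alpha|\leq\cO(t^\infty)(1+X_k^2)$. We also have $\cF_\alpha(t_*)=0$ and $|\langle G_\alpha,\xi_\alpha\rangle|\leq\cO(t^\infty)(1+X_k)$. Summing over $\alpha$, we obtain
\[
X_k(t)^2\leq\cO(t^\infty)+\int_{t_*}^t\cO(s^\infty)X_k(s)^2\,ds,
\]
and Gronwall's inequality proves the claim.
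\end{proof}

\section{Proof of the main result}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T}]
We first fix $h$ as in Section~\ref{S:modulation} and apply Proposition~\ref{P:high} along a sequence $t_*\to0$. On each compact subinterval of $(0,t_0]$, the resulting solutions are eventually defined and bounded in every $H^k$. By \eqref{Z}, so are all of their time derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty_{\mathrm{loc}}((0,t_0]\times\R^3)$ to a solution $(u,n,v)$ of \eqref{Z}. Fatou's lemma shows that the limit belongs to $C^\infty((0,t_0];H^\infty)$ and that
\begin{equation}\label{limit}
(u,n,v)-(\tilde u,\tilde n,\tilde v)=\cO(t^\infty)\quad\text{in every }H^k.
\end{equation}
We set $T=t_0$ and reverse time. Then \eqref{Tu} and \eqref{Tn} follow from \eqref{limit} and Proposition~\ref{P:approx}(ii)--(iii), since $n^h$ is bounded in every $H^k$. If $K=1$, $x_1=0$, and $h$ is radial, then the whole construction is radial.

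It remains to choose $h$ so that the energy equals $E_0$. We return to the time variable in which the singularity is at $t=0$, and we write $E_h$ for the energy of the solution just constructed. The norms of $(\tilde u,\tilde n,\tilde v)$ are bounded by powers of $t^{-1}$. Conservation of energy and \eqref{limit} therefore give
\[
E_h=\lim_{t\to0}E(\tilde u(t),\tilde n(t),\tilde v(t)).
\]

Take $h$ radial about $x_1$ and supported in $\{0<|x-x_1|<r_0\}$. Let $(\tilde n^0,\tilde v^0)$ be the functions in \eqref{tilde} for $h=0$. Then $\tilde n=\tilde n^0+n^h$ and $\tilde v=\tilde v^0+v^h$, where $v^h=-\nabla\int_0^tn^h\,ds$. The free wave satisfies $\|n^h\|^2+\|v^h\|^2=\|h\|^2$. Expanding the energy and using $\nabla\cdot\tilde v^0=-\partial_t\tilde n^0$, we find
\begin{align*}
E(\tilde u,\tilde n,\tilde v)&=E(\tilde u,\tilde n^0,\tilde v^0)+\tfrac12\|h\|^2\\
&\quad+\langle|\tilde u|^2+\tilde n^0,n^h\rangle-\Bigl\langle\partial_t\tilde n^0,\int_0^tn^h\,ds\Bigr\rangle.
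\end{align*}
For small $t$, the support of $n^h$ stays in a compact set that avoids the points $x_p$. On this set $\tilde u\to0$ uniformly, and Proposition~\ref{P:approx}(iv) applies. Writing $E_*$ for the value of $E_h$ at $h=0$, we obtain
\[
E_h=E_*+\langle\nu^1(0),h\rangle+\tfrac12\|h\|^2.
\]

By Proposition~\ref{P:approx}(iv), the function $\nu^1(0)$ is radial about $x_1$ and is not square integrable near $x_1$. We can thus find $h_1$ of the above type with $\|h_1\|=1$ such that $A_1=\langle\nu^1(0),h_1\rangle$ is as large as we wish. As $s$ ranges over $\R$, the energy
\[
E_{sh_1}=E_*+sA_1+\tfrac12s^2
\]
takes every value in $[E_*-\frac12A_1^2,\infty)$. For large $A_1$ this range contains $E_0$, which finishes the proof.
\end{proof}

\end{document}
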